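# On the discreteness of triangle groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove R. Schwartz's conjecture on discrete and faithful complex hyperbolic $(n_1,n_2,n_3)$-triangle groups, $n_1\le n_2\le n_3$, whenever $n_2\ge30$.

## 1. Introduction

Let $3\le n_1\le n_2\le n_3\le\infty$, and let $\Delta$ be the group generated by the reflections $\iota_1,\iota_2,\iota_3$ in the sides of a real hyperbolic triangle whose sides $i$ and $i+1$ make the angle $\pi/n_i$. Choose complex geodesics $C_1,C_2,C_3$ in $\mathbb H^2_{\mathbb C}$ making the same angles. Sending $\iota_i$ to the complex reflection $I_i$ in $C_i$ gives a representation of $\Delta$, which depends on one real parameter. The *type* of $(n_1,n_2,n_3)$ records which of
$$W_A:=I_3I_2I_1I_2,\qquad W_B:=I_1I_2I_3$$
is the first to become elliptic as we move away from the real representation. Grossi [Gro] showed that it is $W_A$ for $n_1\le9$ and $W_B$ for $n_1\ge14$. The remaining triples were classified by Wang [Wan] and Liao–Parker [LiP].

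These results compare two elements of $\Delta$. Their interest comes from the prediction that the two elements govern the whole group.

**1.1. Conjecture** [Sch2, Section 5]. *The representation is discrete and faithful if and only if neither $W_A$ nor $W_B$ is elliptic.*

Our result is the following.

**1.2. Theorem.** *Conjecture 1.1 holds whenever $n_2\ge30$.*

So, for $n_2\ge30$, the word named by the type is the first of *all* elements of infinite order to become elliptic, and the group is discrete until this happens. There is no restriction on $n_1$ or $n_3$, and both types occur. We fall short of the full conjecture: the finitely many pairs $(n_1,n_2)$ with $n_2\le29$ are not treated.

Conjecture 1.1 was known for ideal triangles ([GoP], [Sch1], [Sch3]; a short proof by trapping regions is in [GPr]). It was also known for sufficiently large $n_1$ [Sch4], with no explicit bound that we are aware of. Particular families were settled using Dirichlet and Ford domains, among them $(3,3,n)$ [PWX], $(3,3,\infty)$ [PaW], $(3,n,\infty)$ [XWX] and $(4,4,\infty)$ [JWX]. For $(n,\infty,\infty)$, a sufficient condition is given in [XuZ].

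Like [GoP] and [PWX], we use Dirichlet half-spaces, but we construct no fundamental domain. We centre the half-spaces at the vertex of *smallest* order and study the distance from a point as a height function on a graph, in the spirit of [BeB]. The half-spaces may overlap badly. The main point is that the orbit of the centre never visits the bad overlaps. All decimals below come from evaluating elementary functions at the indicated points and can be checked on a calculator.

## 2. Preliminaries

**2.1. Basic background.** Let $\langle-,-\rangle$ be a hermitian form of signature $+,+,-$ on $\mathbb C^3$, linear in the first argument. Then $\mathbb H^2_{\mathbb C}$ is the set of negative lines, and $\cosh^2(\operatorname{dist}(x,y)/2)=|\langle x,y\rangle|^2/(\langle x,x\rangle\langle y,y\rangle)$ (see [Gol]). For a unit positive vector $p$, the map $R_p:x\mapsto x-2\langle x,p\rangle p$ induces the complex reflection in the complex geodesic (*mirror*) polar to $p$.

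Put $r_i:=\cos(\pi/n_i)$ and $\sigma_i:=1-r_i^2$. As in [Gro, Lemma 2.2.1], take unit polar vectors $p_i$ of the $C_i$ with
$$\langle p_1,p_2\rangle=r_1,\quad\langle p_2,p_3\rangle=r_2,\quad\langle p_3,p_1\rangle=r_3\varepsilon,\qquad|\varepsilon|=1.$$
The parameter is $t:=\operatorname{Re}\varepsilon$, and $\Delta$ acts on $\mathbb C^3$ by $R_i:=R_{p_i}$. Define
$$T_A:=|\langle R_2p_1,p_3\rangle|,\quad D:=4(r_1^2+r_2^2+r_3^2-1-2r_1r_2r_3t),\quad E:=8r_1r_2r_3|\operatorname{Im}\varepsilon|.$$
The Gram determinant of the $p_i$ is $-D/4$. By [Pra] and [Gro, Subsection 2.3],
$$T_A^2=4r_1^2r_2^2-4r_1r_2r_3t+r_3^2,\qquad\operatorname{tr}R_1R_2R_3=1+D\pm iE,$$
and $W_A$ is elliptic if $T_A<1$.

At $t=-1$ both words are loxodromic, so they have infinite order in $\Delta$. This gives the "only if" part of Conjecture 1.1. The case $n_1=\infty$ is the theorem of [Sch1]. Therefore, *from now on, $n_1<\infty$, $n_2\ge30$, and neither $W_A$ nor $W_B$ is elliptic.*

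**2.2. The parameters.** Put $\alpha:=\pi/n_1$, $\sigma:=\sigma_1$ and $\nu:=D-4\sigma$. We have $\sigma_3\le\sigma_2\le\sigma$ and $\sigma_2<0.011$. Expanding the definitions gives
$$2(T_A^2-1)=\nu-4\sigma_2+2\sigma_3+8\sigma\sigma_2,\tag{2.2.1}$$
$$E^2+(D+4\sigma)^2+Z=16D,\qquad Z:=8(\sigma_2+\sigma_3)\nu+16(\sigma_2-\sigma_3)^2+64\sigma\sigma_2\sigma_3.\tag{2.2.2}$$
Since $T_A\ge1$, we get $\nu\ge2(\sigma_2-\sigma_3)+2\sigma_2(1-4\sigma)$. Hence $s:=\sqrt{D/4\sigma}$ satisfies $s^2\ge0.98$, and $s\ge1$ if $n_1\ge6$. Also $Z\le16\sigma_2D$, so
$$E^2\ge15.8D-(D+4\sigma)^2,\qquad(D+4\sigma)^2\le4.1D^2.\tag{2.2.3}$$

One of $(R_1R_2R_3)^{\pm1}$ has trace $1+D+iE$. It is not elliptic and has determinant $-1$, so its eigenvalues are $ie^{-i\omega\pm\lambda}$ and $e^{2i\omega}$ with $\lambda\ge0$. Put
$$w:=\sin\omega,\quad\Gamma:=\cosh\lambda,\quad H:=\Gamma-w,\quad d:=\Gamma-3w,\quad\delta:=w^2-\sigma.$$
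Then $D=2wH$ and $E=2(\Gamma+w)\cos\omega$, so $\omega\in(0,\pi/2]$. Moreover $\nu=2wd+4\delta$, and (2.2.2) takes the two equivalent forms
$$d^2+Z/4=4\delta(\Gamma w+\sigma),\qquad8D\sigma+16\sigma^2+Z=4(4\Gamma w^3-d^2).\tag{2.2.4}$$

**2.2.5. Lemma.** *If $D<1/2$, then*
$$\sigma<\tfrac18,\quad0\le Z\le16\sigma_2\nu+64\sigma\sigma_2^2,\quad\delta\ge0,\quad d\ge0,\quad\tfrac14\le w<\tfrac1{\sqrt8}.$$
*In every case, $D\ge3/8$.*

**Proof.** From $s^2\ge0.98$ we get $\sigma<1/4$. So $s\ge1$, $\sigma<1/8$ and $\nu\ge2(\sigma_2-\sigma_3)+\sigma_2$, which gives the bounds on $Z$. By (2.2.4), $\delta\ge0$ and $d^2\le4\Gamma w^3$. If $w<1/4$, then $d>\Gamma/4$ contradicts the last inequality.

Suppose that $w\ge1/2$. Then $H>0$ and $1-w\le H<1/(4w)$. The expression
$$4\Gamma w^3-d^2-3w^2H^2=4w(1+w^2)H-(1+3w^2)H^2-4w^2(1-w^2)$$
is concave in $H$. It equals $(1-w)^3(3w-1)$ at $H=1-w$, and $(2w^2-\frac34)^2+\frac14-\frac1{16w^2}>0$ at $H=1/(4w)$. So it is positive, and (2.2.4) gives $Z>16\sigma\nu+3\nu^2$. This contradicts the bound on $Z$, because $16(\sigma-\sigma_2)\nu+3\nu^2\ge3\sigma\sigma_2\ge64\sigma\sigma_2^2$. Thus $w<1/2$.

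Suppose that $d<0$. Then $4\delta=\nu+2w|d|$ and $Z/4\le6\sigma_2\nu\le\Gamma w\nu$, so (2.2.4) gives $|d|\ge2\Gamma w^2$. Hence $3w\ge1+2w^2$, which is false for $w<1/2$.

Finally, $D=2wd+4w^2\ge4w^2$ and $D\ge2w(1-w)\ge3/8$. ∎

**2.3. The graph.** Let $\Delta_0:=\langle\iota_1,\iota_2\rangle$. In the real hyperbolic plane, join the fixed point of $\Delta_0$ to its image under $\iota_3$. The translates of this segment form a connected graph $Y$. Its *faces* are $n_2$-gons and $n_3$-gons, an $\infty$-gon being a bi-infinite path. The $2n_1$ edges at a vertex are cyclically ordered and are permuted simply transitively by its stabilizer. Two consecutive edges lie on exactly one face.

Let $o$ represent $C_1\cap C_2$, with $\langle o,o\rangle=-1$. We denote the vertices of $Y$ by the corresponding vectors $\gamma o$; a priori, distinct vertices may give the same vector. The neighbours of $o$, in cyclic order, are $u_j$, $j\in\mathbb Z/2n_1$. Since $|\langle o,p_3\rangle|^2=D/4\sigma$, we can write
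$$u_j=R_{q_j}o=o+2sq_j,\qquad q_j=so+e_j,\qquad e_j\in o^\perp,\quad|e_j|^2=m:=1+s^2.$$
Write points of $\mathbb H^2_{\mathbb C}$ as $x=o+z$ with $z\in o^\perp$, $|z|<1$. Put $g_x(v):=-\langle x,v\rangle$ and $C:=1+2s^2$. Then $g_x(o)=1$ and
$$g_x(u_j)=1-2s\langle x,q_j\rangle=C-2s\langle z,e_j\rangle.$$
The half-space $\mathcal H_j:=\{x:|g_x(u_j)|<1\}$ consists of the points closer to $u_j$ than to $o$. On it,
$$\operatorname{Re}\langle z,e_j\rangle>s,\qquad|\operatorname{Im}\langle z,e_j\rangle|<1/(2s).\tag{2.3.1}$$

The rotations in $\Delta_0$ have two common eigenlines in $o^\perp$, and the reflections interchange them. After reversing the cyclic order if necessary, there are orthonormal coordinates $z=(z_+,z_-)$ and $\chi\in[0,\pi/4]$ such that, for even $j$,
$$\langle z,e_j\rangle=ae^{-i(j-1)\alpha}+be^{i(j-1)\alpha},\qquad a:=\sqrt m\,z_+\cos\chi,\quad b:=\sqrt m\,z_-\sin\chi.\tag{2.3.2}$$
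For odd $j$, the moduli of the two coordinates of $e_j$ are interchanged.

Let $W$ be the rotation taking $u_2$ to $u_0$, followed by $R_{q_0}$. It is conjugate to $(R_1R_2R_3)^{\pm1}$, and $Wo=u_0$, $W^{-1}o=u_2$. By (2.3.2), $\operatorname{tr}W=1+D+2i\mu\sin2\alpha$, where $\mu:=m\cos2\chi$. So $E=2\mu\sin2\alpha$, and $W$ has the eigenvalues listed in 2.2.

Let $M_k$, $k\in\mathbb Z/n_1$, be the mirror through $o$ whose reflection interchanges $u_j$ and $u_{2k+1-j}$. Let $N_k$ be its unit polar vector, and put $T_{kj}:=|\langle e_j,N_k\rangle|$. The coordinates of $N_k$ have equal moduli. So, for fixed $j$,
$$T_{kj}^2=\tfrac m2(1-\sin2\chi\cos\varphi_k),\qquad\varphi_{k+1}-\varphi_k=\pm2\alpha.\tag{2.3.3}$$

**2.3.4. Lemma.** *If $k\equiv j-1$ or $k\equiv j\pmod{n_1}$, then $T_{kj}\in\{r_2,r_3\}$. Otherwise $T_{kj}\ge T_A$.*

**Proof.** By (2.3.3), $T_{kj}^2$ is an affine function evaluated at the vertices of a regular $n_1$-gon. For the mirror $C_3$, the consecutive vertices $I_2C_1,C_2,C_1,I_1C_2$ carry the values
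$$T_A^2,\quad r_2^2,\quad r_3^2,\quad T_A^2+(4r_1^2-1)(r_3^2-r_2^2).$$
The segment from the second of these vertices to any remaining vertex crosses the chord joining the first and the fourth. On that chord the function is at least $T_A^2\ge r_2^2$. ∎

## 3. Proof of the theorem

Given $x$, the *height* of a vertex $v$ is $|g_x(v)|$, an increasing function of $\operatorname{dist}(x,v)$. Call $x$ *generic* if the two ends of every edge have different heights. Generic points are dense.

A face $F$ is *simple with bottom $v$* if every vertex of $F$ is the end of an ascending path in $F$ starting at $v$, and neither neighbour of $v$ in $F$ is a local maximum of the height on $F$.

The next three lemmas are proved in Section 4.

**3.1. Lemma.** *If the cyclic distance between $j$ and $j'$ is at least $3$, then $\mathcal H_j\cap\mathcal H_{j'}=\varnothing$.*

**3.2. Lemma.** *Let $x$ be generic, and let $F$ be a face through $o$ in which both neighbours of $o$ are higher than $o$. If $x$ lies in some $\mathcal H_j$, or is close enough to $o$, then $F$ is simple with bottom $o$.*

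**3.3. Lemma.** *There is a $W$-invariant set $\mathcal C$ that is disjoint from $\mathcal H_0\cap\mathcal H_2$, contains a neighbourhood of $o$, and contains every $\mathcal H_j$ with $j\ne0,2$.*

**Proof of Theorem 1.2.** Take a small open ball $\mathcal B\subset\mathcal C$ centred at $o$, on which Lemma 3.2 applies and which meets no $\mathcal H_j$. Let $x\in\mathcal B$ be generic. Call a vertex *reachable* if it is the end of an ascending path from $o$.

(1) *A reachable vertex $v$ has no two lower neighbours at cyclic distance $2$.*

Otherwise $v=\gamma o$ with $\gamma^{-1}x\in\mathcal H_0\cap\mathcal H_2$. Consider the line of vertices $\gamma W^ko$, $k\in\mathbb Z$. Let $\gamma W^ko$ be the first vertex on this line of an ascending path from $o$ to $v$. If it is $o$ itself, then $(\gamma W^k)^{-1}x\in\mathcal B$. If not, its predecessor is a lower neighbour off the line, so $(\gamma W^k)^{-1}x\in\mathcal H_j$ with $j\ne0,2$. In both cases $\gamma^{-1}x\in\mathcal C$, contrary to Lemma 3.3.

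By Lemma 3.1, a reachable vertex other than $o$ therefore has either one lower neighbour or two consecutive ones.

(2) *Every face through a reachable vertex is simple, with reachable bottom.*

We use induction on the length of the ascending path. The faces through $o$ are covered by Lemma 3.2. Let $v'$ follow $v$ on the path. The two faces containing the edge $vv'$ are covered by induction. Faces in which $v'$ is a local minimum are covered by Lemma 3.2 applied at $v'$.

One more face remains if $v'$ has a second lower neighbour $v''$. In that case $v,v',v''$ lie on a simple face $F$ with reachable bottom, and $v'$ is a local maximum on $F$. So $v''$ is reachable, is not the bottom of $F$, and has a lower neighbour in $F$. Let $F'$ be the other face containing $v'v''$. By (1), $v''$ is a local minimum on $F'$, and Lemma 3.2 applies at $v''$. This proves (2).

By (2), all neighbours of a reachable vertex are reachable. As $Y$ is connected, every vertex is reachable. Hence, for $\gamma\notin\Delta_0$, we have $\operatorname{dist}(x,\gamma o)>\operatorname{dist}(x,o)$ for a dense set of $x\in\mathcal B$. This forces $\gamma o\notin\mathcal B$. Since $\Delta_0$ is finite and acts faithfully, the representation is discrete and faithful. ∎

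## 4. Estimating heights

Letters introduced in a subsection below are local to it.

**4.1. Proof of Lemma 3.1.** We may take $j'=0$. If $j=2k+1$ is odd, then $T_{k0}\ge1$ by Lemma 2.3.4. Hence $|e_0+e_j|=2(m-T_{k0}^2)^{1/2}\le2s$, and (2.3.1) gives $\mathcal H_0\cap\mathcal H_j=\varnothing$.

Let $j$ be even. We may assume $\varphi:=j\alpha/2\in(0,\pi/2]$. Suppose $x\in\mathcal H_0\cap\mathcal H_j$. Add the inequalities $\operatorname{Re}(e^{\pm i\psi}g_x(u_0))<1$ and $\operatorname{Re}(e^{\mp i\psi}g_x(u_j))<1$ and use (2.3.2). With the suitable choice of sign,
$$C\cos\psi-1<s\,(2m+2m\cos2\varphi\cos2\psi-2\mu\sin2\varphi\sin2\psi)^{1/2}.$$
Take $\psi=0,\pi/4,\pi/3$ and square, using $C^2=1+4s^2m$. We obtain
$$m\sin^2\varphi<1,\qquad\mu\sin2\varphi<\sqrt2,\qquad\text{and, if }j=2,\quad\sqrt3E<4+D+4\sigma-2\sigma/D.\tag{4.1.1}$$
In particular $D+4\sigma=4m\sigma<4$, and (2.2.3) gives
$$E^2\ge15.8D-\min\{4.1D^2,16\}.\tag{4.1.2}$$

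Let $j\ge4$. If $n_1\le5$, then $\varphi\ge2\pi/5$, contrary to the first inequality in (4.1.1). Otherwise $m\ge2$, so $2\alpha\le\varphi<\pi/4$ and $n_1\ge9$. By (4.1.2) and $D\ge3/8$, we have $E^2>5$. Then $\mu\sin2\varphi\ge\mu\sin4\alpha=E\cos2\alpha>\sqrt2$, a contradiction. ∎

The case $j=2$ gives the following.

**4.1.3. Lemma.** *If $\mathcal H_0\cap\mathcal H_2\ne\varnothing$, then $D<1/2$ and $\Gamma<1.065$.*

**Proof.** By (4.1.1), $E^2<8$, so $D<1$ by (4.1.2). Hence $n_1\ge6$ and $4\sigma\le D$. If $1/2\le D<1$, then (4.1.1) gives $\sqrt3E<\frac72+2D$. But on this interval (2.2.3) gives $3E^2\ge47.4D-12D^2\ge(\frac72+2D)^2$. So $D<1/2$, and (4.1.1) yields
$$2\sqrt3(\Gamma+w)\cos\omega-2w(\Gamma-w)=\sqrt3E-D<4.$$
For $w\in[0.25,0.354]$, the left side is increasing in $\Gamma$ and concave in $w$. At $\Gamma=1.065$ it exceeds $4.003$ at both ends of this interval. ∎

**4.2. Proof of Lemma 3.2.** Shifting the indices, assume that $F$ contains $u_0$ and $u_1$. Let $n\ge30$ be its number of sides and $o_l$ its vertices, with $o_0=o$.

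If $n=\infty$, then $\langle q_0,q_1\rangle=-1$ and $o_l=o+sl^2(q_0+q_1)+sl(q_0-q_1)$. Write $g_x(o_l)=1+Al^2+Bl$. The vectors $e_0+e_1$ and $e_0-e_1$ are orthogonal, of lengths $2s$ and $2$. So $|z|<1$ implies $4\operatorname{Re}A>|B|^2$. The second derivative of $|1+Al^2+Bl|^2$ in $l$ therefore exceeds $3|B+2lA|^2$, and $F$ is simple by convexity.

Let $n<\infty$ and $\beta:=\pi/n$. Let $f\in M_0$ be the point fixed by the stabilizer of $F$. In suitable orthonormal coordinates centred at $f$, the vertices are the points $\rho(\cos2l\beta,\sin2l\beta)$ of the unit ball, where
$$\rho^2=\frac{s^2}{s^2+\sin^2\beta}>0.988.$$
Let $x$ have coordinates $(\zeta_1,\zeta_2)$, and put $\zeta(\vartheta):=\zeta_1\cos\vartheta+\zeta_2\sin\vartheta$. The height of $o_l$ is proportional to $|1-\rho\zeta(2l\beta)|$. With $\rho':=\rho\cos\beta$ and $\Phi:=|1-\rho'\zeta|^2$, we have
$$|1-\rho\zeta(\vartheta+\beta)|^2-|1-\rho\zeta(\vartheta-\beta)|^2=2\tan\beta\cdot\Phi'(\vartheta).$$
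Since $o$ is a local minimum on $F$, there is $\vartheta_0\in(-\beta,\beta)$ with $\Phi'(\vartheta_0)=0$. At $\vartheta_0$, write
$$\xi=\xi_1+i\xi_2:=\frac{\rho'\zeta}{1-\rho'\zeta},\qquad-iy:=\frac{\rho'\zeta'}{1-\rho'\zeta}.$$
Then $y$ is real, and $|\zeta|^2+|\zeta'|^2<1$ gives
$$|\xi|^2\sin^2\beta+y^2<1+2\xi_1.\tag{4.2.1}$$
Put $\kappa:=\cot\frac{\vartheta-\vartheta_0}2$, $A:=\xi_1+y^2$ and $B:=\xi_1+|\xi|^2$. Then
$$\frac{\Phi(\vartheta)}{\Phi(\vartheta_0)}=1+4\,\frac{A\kappa^2+2\xi_2y\kappa+B}{(1+\kappa^2)^2}.$$
So $\Phi'$ has the sign of $\kappa Q(\kappa)-\xi_2y$, where $Q(\kappa):=A\kappa^2+3\xi_2y\kappa+2B-A$.

*Case 1: $\xi_1\ge1$, or $\xi_1\ge1/3$ and $\xi_2^2\ge9$.* This includes all $x$ close to $o$. Here $A>0$, and $Q\ge0$ on $\mathbb R$ is equivalent to
$$\xi_2^2(8\xi_1-y^2)\ge4(\xi_1+y^2)(y^2-\xi_1-2\xi_1^2).$$
This inequality holds because, by (4.2.1), $y^2<5\xi_1$ and $y^2-\xi_1-2\xi_1^2<(1+2\xi_1)(1-\xi_1)\le10/9$.

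By symmetry, assume $\xi_2y\ge0$. Then $\kappa Q-\xi_2y$ is negative for $\kappa<0$, increasing for $\kappa>0$, and positive at $\kappa=1$. Thus $\Phi$ has a single minimum, at $\vartheta_0$, and a single maximum, more than $\pi/2$ away from it. Hence $F$ is simple with bottom $o$.

*Case 2: $\xi_1<1/3$, or $\xi_1<1$ and $\xi_2^2<9$.* We show that $x\notin\mathcal H_j$ for $j\ne0,1$, so that this case does not occur. Put $T:=T_{0j}$ and normalize $f=o+z_f$. The components of $e_j$ along $M_0$ and along $N_0$ have moduli $\sqrt{m-T^2}$ and $T$. Those of $z-z_f$ have moduli
$$\frac{(1-\rho^2)|\zeta(0)|}{|1-\rho\zeta(0)|}\qquad\text{and}\qquad\frac{\sqrt{1-\rho^2}\,|\zeta'(0)|}{|1-\rho\zeta(0)|}.$$
We have
$$\rho'(1+\xi)\zeta(0)=\xi\cos\vartheta_0+iy\sin\vartheta_0,\qquad\rho'(1+\xi)\zeta'(0)=\xi\sin\vartheta_0-iy\cos\vartheta_0.$$
It follows that $\operatorname{Re}[(1+\xi)(1-\rho\zeta(0))]\ge2-\sec\beta>0.994$. Also $s\sqrt{1-\rho^2}=\rho\sin\beta$ and $\sqrt{m-T^2}\le1.006s$. Since $2\tan\beta/0.994<0.212$,
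$$|g_x(u_j)-g_f(u_j)|\le0.212\big[(T+1.006)|\xi|\sin\beta+(T+0.012)|y|\big].$$
By (4.2.1), either $|\xi|^2\sin^2\beta+y^2<5/3$, or $|\xi|\sin\beta<0.331$ and $y^2<3$. Either way,
$$|g_x(u_j)-g_f(u_j)|\le0.62+0.44\max\{T-1,0\}.\tag{4.2.2}$$

Next put $Y_j:=\langle f,q_j\rangle$. From $|Y_j+s|^2\le m-T^2$ we get
$$|g_f(u_j)|^2=|1-2sY_j|^2\ge2T^2-1+(2+4s^2)|Y_j|^2.$$
The vector $q_j$ is the reflection of $q_0$ or $q_1$ in $M_k$, where $k=\lfloor j/2\rfloor\not\equiv0\pmod{n_1}$. Both $q_0$ and $q_1$ are orthogonal to $f$. By Lemma 2.3.4, $|Y_j|\ge2r_2\rho|\sin k\alpha|$, so $|Y_j|^2\ge3.9\sin^2k\alpha$.

If $j=n_1$ or $j=n_1+1$, then $r_2\le T\le1$ and $\sin^2k\alpha\ge3/4$. So $|g_f(u_j)|>4$, and (4.2.2) finishes the argument. Otherwise $T\ge T_A\ge1$, and
$$|g_f(u_j)|^2\ge2T^2-1+3.9(D+2\sigma),\qquad\big(1.62+0.44(T-1)\big)^2\le2.63+0.72(T^2-1).$$
By (2.2.1), $2(T^2-1)\ge D-4\sigma-0.044$. So the first right-hand side exceeds the second by at least $4.54D-1.66$, which is positive since $D\ge3/8$. Now (4.2.2) gives $|g_x(u_j)|>1$. ∎

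**4.3. Proof of Lemma 3.3.** If $\mathcal H_0\cap\mathcal H_2=\varnothing$, take $\mathcal C=\mathbb H^2_{\mathbb C}$. Otherwise, by Lemmas 2.2.5 and 4.1.3,
$$\tfrac38\le D<\tfrac12,\quad\Gamma<1.065,\quad\tfrac14\le w<\tfrac1{\sqrt8},\quad\alpha\le\min\{\omega,\tfrac\pi9\},\quad s\ge1.$$
Put
$$\theta:=\tfrac\pi2-3\omega,\qquad G:=\Gamma-\cos\theta,\qquad S:=\sin^2\theta+\sinh^2\lambda=G(\Gamma+\cos\theta).$$
Then $\cos\theta=3w-4w^3\ge11/16$ and $0<G\le1.6w$.

*Coordinates.* The map $W':=-ie^{i\omega}W$ has eigenvalues $e^{\pm\lambda}$ and $e^{-i\theta}$. Write $o=o'+o''$, where $o''$ lies in the positive eigenline of $e^{-i\theta}$ and $o'\perp o''$. On the plane orthogonal to this eigenline, $W'+W'^{-1}=2\Gamma$. There the operator $L:=\frac i2(W'-W'^{-1})$ is self-adjoint, with $L^2=-\sinh^2\lambda$. Put
$$\ell:=g_x(o'),\quad\ell':=g_x(Lo'),\quad c:=g_x(o''),\quad\eta:=\ell'-\ell\sin\theta.$$
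The numbers $g_k:=g_x(W'^ko)$ satisfy
$$g_0=\ell+c=1,\qquad g_{\pm1}=\Gamma\ell\pm i\ell'+e^{\pm i\theta}c.$$
Define $U,V$ by $g_x(u_0)=U-iV$ and $g_x(u_2)=U+iV$. Then
$$\begin{aligned}U&=C-2s(a+b)\cos\alpha=\cos2\omega+wG\ell+\eta\cos\omega,\\V&=2s(a-b)\sin\alpha=\sin2\omega+G\ell\cos\omega-w\eta.\end{aligned}\tag{4.3.1}$$
At $x=o$ we have $U=C$ and $V=0$. There $\ell=\ell_0$ and $\ell'=\tau\ell_0$, where
$$\ell_0=\frac{Cw-\cos\theta}G=1+\frac{H\delta}{\sigma G},\qquad\tau-\sin\theta=G\,\frac{C\cos\omega-\sin\theta}{Cw-\cos\theta}>G\cot\omega.\tag{4.3.2}$$
The vectors $o'$, $Lo'-\tau o'$, $o''$ are orthogonal, with squared norms $-\ell_0$, $\ell_0(\tau^2+\sinh^2\lambda)$, $\ell_0-1$. We have $\ell_0>1$: otherwise $c=0$ and $g_1+g_{-1}=2\Gamma g_0$, so $\mathcal H_0\cap\mathcal H_2=\varnothing$. Since $x$ is negative,
$$|c|^2\le\Big(1-\frac1{\ell_0}\Big)\Big(|\ell|^2-\frac{|\ell'-\tau\ell|^2}{\tau^2+\sinh^2\lambda}\Big).\tag{4.3.3}$$

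*The invariant set.* Define
$$\Psi:=|\eta|^2\sin\theta+S\operatorname{Re}(\eta\bar\ell)=\sin\theta\,(|\ell'|^2-|\ell|^2\sinh^2\lambda)-(\sin^2\theta-\sinh^2\lambda)\operatorname{Re}(\ell'\bar\ell).$$
Replacing $x$ by $W'^{-1}x$ sends $(\ell,\ell')$ to $(\Gamma\ell+i\ell',\,\Gamma\ell'-i\ell\sinh^2\lambda)$, and this preserves $\Psi$. So $\mathcal C:=\{\Psi\ge0\}$ is $W$-invariant. It contains a neighbourhood of $o$, because $\tau>\sin\theta$.

Put $k_1:=(1-1/\ell_0)/(\tau^2+\sinh^2\lambda)$ and
$$K:=\Big(1-\frac1{\ell_0}\Big)\Big(1-\frac{(\tau-\sin\theta)^2}{\tau^2+\sinh^2\lambda}\Big)>0.$$
The right side of (4.3.3) is equal to each of
$$\frac{K\operatorname{Re}(\ell'\bar\ell)-k_1\Psi}{\sin\theta}\qquad\text{and}\qquad K\Big(|\ell|^2-\frac{|\eta|^2}S\Big)+\frac{2k_1(\tau-\sin\theta)}S\,\Psi.$$
Therefore
$$|c|^2\le\frac{K\operatorname{Re}(\ell'\bar\ell)}{\sin\theta}\ \text{ on }\mathcal C,\qquad|c|^2\le K\Big(|\ell|^2-\frac{|\eta|^2}S\Big)\ \text{ off }\mathcal C.\tag{4.3.4}$$
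Put $P:=\tan(\omega+\alpha)(\Gamma+\cos\theta)/\sin\theta$. In 4.4 we prove that
$$K\le0.7,\qquad K\le1.6\sin^2\theta,\qquad K+\frac{P^2}{(1+P)^2}\le1.\tag{4.3.5}$$

(1) *$\mathcal C$ is disjoint from $\mathcal H_0\cap\mathcal H_2$.*

Let $x\in\mathcal C$. If $\ell'=0$, then $c=0$ and $|g_{\pm1}|\ge|g_0|$. Otherwise, rescale $x$ so that $\ell'=1$, and write $\ell=\xi/\sin\theta+iy$ with $\xi,y$ real. By (4.3.4), $|c|^2\le K\xi/\sin^2\theta$, so $\xi\ge0$. The inequality $\Psi\ge0$ reads
$$(1-\xi)\sin\theta\ge(|\ell|^2\sin\theta-\operatorname{Re}\ell)\sinh^2\lambda,$$
which fails for $\xi>1$. So $\xi\in[0,1]$.

Assume $y\ge0$; otherwise conjugate and use $g_{-1}$ in place of $g_1$. Since $|c|\le|\ell|$,
$$\begin{aligned}|g_1|^2-|g_0|^2&\ge|\Gamma\ell+i|^2-|\ell|^2-2|c|\,|(\Gamma-e^{i\theta})\ell+i|\\&\ge2y+1-2|c|\,|(1-e^{i\theta})\ell+i|.\end{aligned}$$
Here $|(1-e^{i\theta})\ell+i|^2\le(2y+1)^2\big((1-\xi)^2+\xi^2\tan^2\frac\theta2\big)$. By (4.3.5) and $\cos^4\frac\theta2\ge(27/32)^2>0.7$,
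$$4|c|^2\big((1-\xi)^2+\xi^2\tan^2\tfrac\theta2\big)\le6.4\,\xi(1-\xi)^2+\xi^3\le1.$$
The last inequality amounts to $7.4\xi^2-5.4\xi+1\ge0$. Thus $|g_1|\ge|g_0|$, which proves (1).

(2) *We have*
$$s\cos2\chi-\sin2\chi>0.913,\qquad C-2s(s\sin2\chi+\cos2\chi)>0.913.\tag{4.3.6}$$

Define $T\ge0$ by $T^2=\frac m2(1-\sin2\chi)$. By (2.3.3) and Lemma 2.3.4,
$$1\ge T^2\ge r_2^2-(m-2T^2)\sin^2\tfrac\alpha2.$$
We have $s^2\sin^2\frac\alpha2=D/(16\cos^2\frac\alpha2)<0.0323$ and $m\le2s^2$. Hence $T^2>1/2$, so $m-2T^2<s^2$, and then $T^2>0.9567$.

Now substitute $\sin2\chi=1-2T^2/m$ and $\cos2\chi=2T\sqrt{m-T^2}/m$. Both left sides in (4.3.6) are at least $2T^2-1$. For the first, use $\sqrt{m-T^2}\ge s$. For the second, use $2sT\sqrt{m-T^2}\le s^2T^2+m-T^2$. This proves (2).

Below, $\varrho\in(0,\pi/4]$ is defined by $\cos\varrho=s/\sqrt m$.

(3) *$\mathcal H_j\subset\mathcal C$ for odd $j$.*

On $\mathcal H_j$, (2.3.1) gives $|z_+|\sin\chi+|z_-|\cos\chi>\cos\varrho$. So $|z_+|\le\sin(\chi+\varrho)$ and $2|a|\le1+s\sin2\chi+\cos2\chi$. By (4.3.1) and (4.3.6),
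$$\operatorname{Re}(V\cos\alpha-U\sin\alpha)\le\sqrt D\cos\alpha-0.91\sin\alpha.\tag{4.3.7}$$

Now let $x\notin\mathcal C$, and put $y:=-\eta\sin\theta/(S\ell)$. Then $|y|^2<\operatorname{Re}y$, and $|c/\ell|^2\le K(1-|y|^2)$ by (4.3.4). The Cauchy–Schwarz inequality and (4.3.5) give
$$|c/\ell|+P|y|\le\big(1-|y|^2+(1+P)^2|y|^2\big)^{1/2}\le|1+Py|.$$
Since $1/\ell=1+c/\ell$, we get $|1/\ell-(1+Py)|\le|1+Py|$, that is, $\operatorname{Re}(\ell(1+Py))\ge1/2$. By (4.3.1),
$$\begin{aligned}\operatorname{Re}(V\cos\alpha-U\sin\alpha)&=\sin(2\omega-\alpha)+G\cos(\omega+\alpha)\operatorname{Re}(\ell(1+Py))\\&\ge(E/4+2w^3\cos\omega)\cos\alpha-(\cos2\omega+Gw/2)\sin\alpha.\end{aligned}$$
We have $E/4=\frac12(H+2w)\cos\omega\ge\sqrt D\cos\omega$. Hence
$$E/4+2w^3\cos\omega-\sqrt D\ge w^2(\sin2\omega-0.37)>0.007.$$
Also $0.91-\cos2\omega-Gw/2\ge1.2w^2-0.09\ge-0.015$, and $\tan\alpha<0.37$. So (4.3.7) fails at $x$, which proves (3).

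(4) *$\mathcal H_j\subset\mathcal C$ for even $j\ne0,2$.*

Let $x\in\mathcal H_j$, and put $y:=(a-\bar b)e^{-i(j-1)\alpha}$. By (2.3.2), $\operatorname{Im}y=\operatorname{Im}\langle z,e_j\rangle$, so $|\operatorname{Im}y|<1/(2s)$. By (2.3.1), the real parts of $z_\pm e^{\mp i(j-1)\alpha}$ form a point in the segment of the unit disc with angular radius $\varrho$ about the direction $\chi$. Hence
$$\operatorname{Re}y\ge\sqrt m\cos(2\chi+\varrho)=s\cos2\chi-\sin2\chi>0.913.$$
So $|\arg y|<\sin\alpha/(0.913\sqrt D)<1.8\alpha$. As $j\ne0,2$, it follows that
$$|\arg(a-\bar b)|>1.2\alpha\quad\text{on }\mathcal H_j.\tag{4.3.8}$$

Now let $x\notin\mathcal C$, and put $B:=10G/3$. With $c=1-\ell$ and $K$ replaced by $0.7$, the second inequality in (4.3.4) becomes
$$\frac{|G\ell-B|^2}{0.7B^2}+\frac{|\eta|^2}{B(\Gamma+\cos\theta)}\le1.$$
By (4.3.1) and Cauchy–Schwarz, $|\operatorname{Im}U|<1.2\operatorname{Re}V$ provided that
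$$1.44(\sin2\omega+B\cos\omega)^2>0.7B^2(1.44\cos^2\omega+w^2)+B(\Gamma+\cos\theta)(1.44w^2+\cos^2\omega).$$
Substituting $\Gamma+\cos\theta=0.3B+6w-8w^3$, the difference of the two sides is
$$5.76w^2\cos^2\omega-Bw(0.24+0.4w^2-3.52w^4)-B^2(1.264w^2-0.132).$$
Since $B\le16w/3$ and $w^2<1/8$, this is at least $(5.04-1.55-0.74)w^2>0$. By (4.3.1), we obtain $|\arg(a-\bar b)|<\arctan(1.2\tan\alpha)\le1.2\alpha$. So $x\notin\mathcal H_j$ by (4.3.8). ∎

**4.4. Proof of (4.3.5).** We keep the notation of 4.3 and put $\Lambda:=K/(1-K)$. The third inequality in (4.3.5) is equivalent to $\Lambda\le(1+2P)/P^2$.

The quotient $(\tau-\sin\theta)^2/(\tau^2+\sinh^2\lambda)$ increases with $\tau>\sin\theta$. At $\tau=\sin\theta+G\cot\omega$ it equals $G\cos^2\omega/H$. By (4.3.2), $K\le\delta(H-G\cos^2\omega)/(H\delta+\sigma G)$. Since $H-G\cos^2\omega=2w-4w^3+w^2G\le2w\cos^2\omega$, we obtain
$$\Lambda\le\frac{2\delta}{wG},\qquad\text{while}\qquad P\le\bar P:=\frac{(1.065+\cos\theta)\tan2\omega}{\sin\theta}.$$
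The bound $\bar P$ increases with $w$, and $\sin\theta$ decreases.

*Let $w\le0.28$.* Then $\Lambda\le2w/(1-\cos\theta)\le2.26$, so $K<0.694<1.6\sin^2\theta$. Next,
$$\delta\tan(\omega+\alpha)=\frac{\sin(\omega-\alpha)\sin^2(\omega+\alpha)}{\cos(\omega+\alpha)}\le\frac{32\,\omega^3}{27\cos2\omega}.$$
Therefore
$$\Lambda P\le\frac{64\,\omega^3(1+\cos\theta)}{27\,w\cos2\omega\,(1-\cos\theta)\sin\theta}.$$
The right side increases with $w$ and is less than $2.47$ at $w=0.28$. As $\bar P<1.76$, we get $\Lambda P<2+1/P$.

*Let $w\ge0.28$.* By Lemma 2.2.5, $Z/4\le4\sigma_2(2wd+4\delta)+2\sigma_2^2$. So (2.2.4) gives
$$4\delta(\Gamma w+\sigma-4\sigma_2)\le d^2+8w\sigma_2d+2\sigma_2^2\le(d+0.016)^2.$$
Here $\Gamma w+\sigma-4\sigma_2\ge\Gamma w-0.033\ge0.875\,\Gamma w$. Since $G=d+4w^3$,
$$\Lambda\le\frac{(d+0.016)^2}{1.75\,\Gamma w^2(d+4w^3)}.$$
This bound increases with $\Gamma$ and, at $\Gamma=1.065$, decreases with $w$. Evaluating it at the left end of each interval below, and $\theta$ and $\bar P$ at the right end, we obtain:

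| $w$ | $\Lambda\le$ | $K\le$ | $1.6\sin^2\theta\ge$ | $P\le$ | $(1+2P)/P^2\ge$ |
|---|---|---|---|---|---|
| $[0.28,\,0.29]$ | $1.28$ | $0.57$ | $0.64$ | $1.94$ | $1.29$ |
| $[0.29,\,0.31]$ | $0.98$ | $0.50$ | $0.54$ | $2.34$ | $1.03$ |
| $[0.31,\,0.354]$ | $0.51$ | $0.34$ | $0.348$ | $3.70$ | $0.61$ |

Each row gives all three inequalities. ∎
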